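\documentclass[a4paper]{amsart}
\usepackage{amssymb, mathtools, fullpage, enumerate, hyperref}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Hf}{H^1_{\mathrm{f}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\ad}{ad}
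\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The symmetric square at supersingular primes]{The main conjecture for the symmetric square of an elliptic curve at supersingular primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the equivariant Iwasawa main conjecture, in Kato's formulation, for the symmetric square of a semistable elliptic curve, at every supersingular prime $p \ge 5$ and over every real abelian field. We deduce Bloch--Kato formulae for the twisted $L$-values.
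\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $E/\QQ$ be a semistable elliptic curve of conductor $N$, and let $p \ge 5$ be a prime of good reduction. The main conjecture for
\[ T = \Sym^2 T_pE \]
predicts that the cohomology of $T$ over cyclotomic towers is governed by the critical values of the functions $L(\Sym^2 E \otimes \chi, s)$. It was formulated by Coates and Schmidt \cite{CS} for ordinary $p$. For general $p$ it is a case of Kato's conjecture \cite{Ka}.

Most of the known results concern ordinary primes. Loeffler and Zerbes \cite{LZ19} used Beilinson--Flach classes to obtain an approximation to one divisibility. Their classes come from the whole tensor square, and this has two consequences: a Kubota--Leopoldt $L$-function appears in the bound, and trivial and quadratic twists must be excluded. They later treated the adjoint itself using Hilbert modular surfaces \cite{LZ23}. Other approaches are due to Urban (see \cite{Ur}) and to Sangiovanni and Skinner.

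At supersingular primes the Beilinson--Flach classes are unbounded. B\"uy\"ukboduk, Lei and Venkat \cite{BLV} split them into bounded classes and proved one divisibility after inverting $p$. The Kubota--Leopoldt factor is still present in their theorem, and the twisting character must in particular satisfy $\chi(p) \ne \pm 1$. To our knowledge the opposite divisibility has not been established at a supersingular prime outside the CM case, for which see \cite{Lei}. Exact formulae for individual $L$-values are known for the trivial character \cite{Wi, TW, DFG}, and under further hypotheses for even quadratic characters unramified at $p$ \cite{TU}.

\subsection{Our results}

From now on $p$ is supersingular. Then $a_p(E) = 0$, and by results of Serre the representation $\rho: G_\QQ \to \GL_2(\Zp)$ on $T_pE$ is surjective. We make no further hypothesis.

Fix embeddings of $\overline{\QQ}$ into $\CC$ and $\overline{\QQ}_p$, and let $v$ be the valuation with $v(p) = 1$. Let $\omega$ be a N\'eron differential, and put $\Omega = \frac{1}{2\pi}\big|\int_{E(\CC)} \omega \wedge \bar\omega\big|$. For an abelian field $F$, the dual exponential maps $H^1(F, T)$ to $(F \otimes \Qp)\,\omega^{\otimes 2}$. If $\chi$ is a character of $\Gal(F/\QQ)$, we write $\exp^*_\chi(x)$ for the image of $\sum_\sigma \chi(\sigma) \exp^*(\sigma x)/\omega^{\otimes 2}$ in $\overline{\QQ}_p$.

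Now let $F$ be any real abelian field and $F_\infty$ its cyclotomic $\Zp$-extension. Let $M$ be the product of the primes ramified in $F_\infty$, and write $L_M$ for an $L$-function without its Euler factors at these primes.

\begin{lettertheorem}[Corollary \ref{cor:interp}]\label{thmA}
There is a unique class $z_F \in H^1_{\Iw}(F_\infty, T)$ such that
\[ \exp^*_\chi(z_F) = L_M(\Sym^2 E \otimes \chi, 1)/\Omega \]
for every finite-order character $\chi$ of $\Gal(F_\infty/\QQ)$.
\end{lettertheorem}

Let $C_F = R\Gamma_{\Iw}(\cO_{F_\infty}[1/M], j_*T)$, where $j$ is the inclusion of the generic point. This is a perfect complex over $\Lambda_F = \Zp[[\Gal(F_\infty/\QQ)]]$, and there is a canonical injection $\det^{-1} C_F \to H^1_{\Iw}(F_\infty, T)$. Our main result is the following.

\begin{lettertheorem}[Theorem \ref{thm:main}]\label{thmB}
The class $z_F$ is the image of a $\Lambda_F$-basis of $\det^{-1} C_F$.

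In particular, let $\psi$ be any even Dirichlet character, of conductor $N_\psi$. Put $\Lambda = \Zp[\psi][[\Gal(\QQ_\infty/\QQ)]]$ and $\mathbf{H}^i = H^i(\ZZ[1/pN_\psi], j_*T \otimes \Lambda(\psi))$, and let $z_\psi \in \mathbf{H}^1$ be the corresponding specialisation. Then
\[ \operatorname{char}_\Lambda \mathbf{H}^2 = \operatorname{char}_\Lambda\left(\mathbf{H}^1/\Lambda z_\psi\right). \]
\end{lettertheorem}

This equality is integral. The character $\psi$ may be trivial, and its order and conductor are unrestricted. We treat only even characters, which are those for which $s = 1$ is critical. The conjectures of \cite{BLV} are stated on the other side of the functional equation, and we do not carry out the comparison with them.

Let $A = \ad^0 E[p^\infty]$. For a finite set $\Sigma$ of primes different from $p$, let $\Sel^\Sigma(F) \subset H^1(F, A)$ be the group of classes which are unramified outside $\Sigma \cup \{p\}$ and lie in $\Hf$ above $p$. A superscript $\Sigma$ on an $L$-function means that the Euler factors at $\Sigma$ are omitted.

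\begin{lettertheorem}[\S\ref{sect:end}]\label{thmC}\mbox{~}
\begin{enumerate}[(i)]
\item Let $\chi$ be an even Dirichlet character with $\chi(p) \ne \pm 1$, for instance any even character ramified at $p$. Then the $p$-part of the Tamagawa number conjecture holds for $L(\Sym^2 E \otimes \chi, 1)$: with $H^i = H^i(\ZZ[1/pN_\chi], j_*T \otimes \chi)$, the order of $H^2$ equals the index in $H^1$ of the module generated by the image of $z_\chi$.
\item Let $F$ be a real abelian field of degree $d$ and discriminant $d_F$, at most tamely ramified at $p$. Suppose $\Sigma$ contains the prime factors of $Nd_F$ other than $p$. Then
\[ \len_{\Zp} \Sel^\Sigma(F) = v(\cL^\Sigma_F), \qquad \text{where } \cL_F^\Sigma = \frac{d_F^2\, L^\Sigma(\Sym^2 E/F, 2)}{(\pi^2\Omega)^d}. \]
\end{enumerate}
\end{lettertheorem}

The proof has three steps. We start from the Beilinson--Flach class of \cite{LZ16} attached to two \emph{different} $p$-stabilisations, and we keep both its symmetric and its alternating part. The symmetric part becomes bounded after division by a logarithm, as in \cite{BLV}. The alternating part is an $L$-value times a cyclotomic unit, as in Dasgupta's work \cite{Da}. The local condition at $p$ ties the two parts together. This gives a reciprocity law for a class which should be $z_F$ times a Kubota--Leopoldt $L$-function.

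Next we divide by this $L$-function. We add variables to the Iwasawa algebra by taking limits of tame characters, and we choose them so that the unwanted factor has no zero in common with the algebraic $L$-function. The choice of primes follows Mazur and Rubin \cite{MR}. The limits are those of Taylor--Wiles patching, applied to Galois cohomology as in \cite{Sw}; see \cite{KN, BT} for other uses of auxiliary families. This step proves Theorem \ref{thmA} and one inclusion in Theorem \ref{thmB}.

Finally, we produce Selmer classes from congruences between Hilbert modular forms. The use of base change, and of standard $L$-values to compare periods, is due to Hida and to Tilouine and Urban (see \cite{TU}). We need a non-vanishing theorem modulo $p$ of the kind recently proved by He and Yan \cite{HY}.

\subsection{Organisation of the paper}

We fix notation for $L$-functions in \S\ref{sect:L}, and study global and local cohomology in \S\ref{sect:coh}. The three steps above occupy \S\ref{sect:ES}, \S\ref{sect:bound} and \S\ref{sect:lower}. Appendix \ref{app} gives a direct proof of the non-vanishing statement.

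\section{L-functions}\label{sect:L}

\subsection{Complex L-functions}

We write $\doteq$ for equality up to a unit of the ring under consideration; for numbers, this means up to an algebraic $p$-adic unit. Dirichlet characters are primitive, and $\chi(\ell)$ is the value of $\chi$ on arithmetic Frobenius.

Let $f = \sum a_n q^n$ be the newform of $E$, and $\alpha_\ell, \beta_\ell$ its Hecke roots. Put $\alpha = \alpha_p$ and $\beta = \beta_p = -\alpha$. By Mazur's theorem on the Manin constant, there is a map $X_0(N) \to E$ pulling $\omega$ back to a $p$-unit multiple of $2\pi i f(z)dz$. The N\'eron periods satisfy $\Omega_E^+\Omega_E^- \doteq \pi\Omega$.

The Euler factor of $L(\Sym^2 E \otimes \chi, s)$ at $\ell$ has value $P_\ell(\chi(\ell))^{-1}$ at $s = 1$, where
\[ P_\ell(X) = (1 - X)(1 - \alpha_\ell^2 X/\ell)(1 - \beta_\ell^2 X/\ell) \quad (\ell \nmid N), \qquad P_\ell(X) = 1 - X/\ell \quad (\ell \mid N). \]
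In particular $P_p(X) = (1 - X)(1 + X)^2$. For even $\chi$ put
\[ \cL(\chi) = L(\Sym^2 E \otimes \chi, 1)/\Omega, \qquad \cL_M(\chi) = \cL(\chi) \prod_{\ell \mid M} P_\ell(\chi(\ell)). \]
The number $\cL(\chi)$ is algebraic by Sturm's theorem, and non-zero by the theorem of Jacquet and Shalika and the functional equation; see \cite[\S 2]{LZ19}. If $F$ is real abelian of degree $d$, the functional equation gives
\begin{equation}\label{eq:FE}
\prod_{\chi \in \Gal(F/\QQ)^\wedge} \cL(\chi) \doteq d_F^{3/2}\, L(\Sym^2 E/F, 2)/(\pi^2\Omega)^d.
\end{equation}

\subsection{Branches and levels}

Let $\Gamma = \Gal(\QQ_\infty/\QQ) \cong \Zp$, with topological generator $\gamma$. Let $\cH$ be the ring of analytic functions on the open disc $|\gamma - 1| < 1$. Tensor products with $\cH$ are over $\Zp[[\Gamma]]$.

A \emph{branch} is an even character $\psi_0$ of order prime to $p$. Fix one, put $\cO = \Zp[\psi_0]$, and let $m_0$ be the prime-to-$p$ part of its conductor. Note that $\cO$ is unramified. A \emph{level} is a product $m$ of $m_0$ and distinct primes $\ell \nmid m_0$ with $\ell \equiv 1 \bmod p$. Let $G_m$ be the maximal $p$-quotient of $(\ZZ/m)^\times$, and put
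\[ R_m = \cO[[\Gamma \times G_m]]. \]
Let $\theta: G_\QQ \to R_m^\times$ be the product of $\psi_0$ and the tautological character. The ring $R_m$ is local, reduced and Cohen--Macaulay, and it has a unique minimal prime $\fp$ over $p$.

By a \emph{character of $R_m$} we mean a finite-order specialisation $\chi$ of $\theta$. Its \emph{depth} is the exponent of $p$ in its conductor, and its \emph{level} is the prime-to-$p$ part of its conductor. Put
\[ \fg_M(\chi, n) = \sum_{a \in (\ZZ/M)^\times} \chi(a) e^{2\pi i an/M}, \qquad \fg_M(\chi) = \fg_M(\chi, 1). \]
If $\chi$ is a character of $R_m$ of depth $n$, and $M = mp^n$, then
\begin{equation}\label{eq:nu}
\fg_M(\chi)\fg_M(\bar\chi) = p^n \nu(\chi), \qquad \nu = m_0 \prod_{\ell \mid m/m_0} \big(\ell - (\ell - 1)e_\ell\big) \in R_m^\times,
\end{equation}
where $e_\ell$ is the idempotent of the trivial character of $G_\ell$. For $x$ in a $\Gal(\QQ(\mu_M)/\QQ)$-module we write $x^\chi = \sum_\sigma \chi(\sigma)\sigma x$.

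\section{Cohomology groups}\label{sect:coh}

\subsection{Global cohomology}

Let $C_m = R\Gamma(\ZZ[1/mp], j_*T \otimes \theta)$. The residual representation has no invariants, and the minus part of $T$ for complex conjugation has rank one. So $C_m$ is represented by a matrix $R_m^{r+1} \to R_m^r$, placed in degrees $1$ and $2$. The vector of signed maximal minors is a class
\[ b_m \in H^1(C_m), \]
well defined up to a unit, which we call the \emph{basic class}. It is the image of a basis of $\det^{-1} C_m$.

By \cite[Theorem B]{NT}, we have $\Hf(F, \ad^0 V_pE) = 0$ for every totally real field $F$. By Poitou--Tate duality, $H^2(C_m)$ therefore has finite specialisation at all but finitely many characters. Hence $H^2(C_m)$ is torsion, $H^1(C_m)$ is torsion-free of rank one, and $b_m$ has zero annihilator. The localisation triangle at $\ell$ shows that under $R_{m\ell} \to R_m$ we have
\begin{equation}\label{eq:bnorm}
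b_{m\ell} \mapsto P_\ell(\theta(\ell))\, b_m \quad \text{up to a unit}.
\end{equation}

The complex $C_m^{(1)} = R\Gamma(\ZZ[1/mp], \Zp(1) \otimes \theta)$ has the same shape. Let $\zeta_M = e^{2\pi i/M}$ and $u_M = (1 - \zeta_M)(1 - \zeta_M^{-1})$. The numbers $u_{mp^n}$ for $n \ge 1$ define a class $\bu_m \in H^1(C_m^{(1)})$. By the theorem of Burns and Greither \cite[Theorem 6.1]{BG}, this is the basic class of $C_m^{(1)}$.

\subsection{Local cohomology groups}

We work semi-locally, over the rings $\Qp \otimes \QQ(\mu_{mp^n})$, and write $x_n$ for the $n$-th layer of an Iwasawa cohomology class $x$. Power series in $X$ have coefficients in $\Qp \otimes \QQ(\mu_m)$, and $\varphi, \psi$ are Fontaine's operators on them. Put $Q = \varphi(X)/X$.

Since $a_p = 0$, the Wach module of $T_pE$ has a basis lifting $(\omega, \varphi\omega)$ in which $\varphi$ is antidiagonal, with entries $1$ and $-Q^{-1}$ \cite{BLZ}. Hence
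\[ T|_{G_{\Qp}} = \Zp(1)(\eta) \oplus W, \]
where $\eta$ is the unramified quadratic character. The Wach module of $W$ has a basis with $\varphi e_1 = e_2$ and $\varphi e_2 = Q^{-2}e_1$. Explicitly,
\[ e_i = \lambda_i v_i, \qquad v_1 = \omega^{\otimes 2}, \quad v_2 = \varphi v_1, \qquad \lambda_1 = \prod_{j \ge 0} \varphi^{2j}(Q/p)^2, \quad \lambda_2 = \varphi\lambda_1, \]
and $\varphi v_2 = p^{-2}v_1$. The representation $W/p$ is absolutely irreducible. So $R\Gamma(\Qp, W \otimes \theta)$ is a free module of rank $2$, placed in degree $1$.

The map $\exp^*$ on the cohomology of $T$ factors through that of $W$. By \cite[Theorems A.3 and II.6]{Be}, the Iwasawa cohomology of $W$ consists of the elements $x = h_1e_1 + h_2e_2$ with $h_i$ integral and $\psi x = x$, and
\begin{equation}\label{eq:exp}
\exp^*(x_n) = p^{-n}(\varphi^{-n}x)(\zeta_{p^n} - 1) \qquad (n \ge 1).
\end{equation}
In this formula $\varphi^{-n}$ acts only on the coefficients and on the $v_i$.

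\begin{lemma}\label{lem:integral}
Let $x \in H^1_{\Iw}(W)[1/p]$. Suppose that $p^n\left(\exp^*(x_n) - p^{-1}\exp^*(x_{n-1})\right)$ is an integral multiple of $\omega^{\otimes 2}$ for all $n \ge 2$. Then $x \in H^1_{\Iw}(W)$.
\end{lemma}

\begin{proof}
We have $(1 - \varphi)x = w_1e_2 + w_2Q^{-2}e_1$, where $w_1 = h_2 - \varphi h_1$ and $w_2 = Q^2h_1 - \varphi h_2$. The series $\varphi^j(Q)$ vanishes at $\zeta_{p^n} - 1$ if $j = n - 1$. Its value there has valuation $p^{j+1-n}$ for smaller $j$, and is $p$ for larger $j$.

So by \eqref{eq:exp}, the coefficient of $\omega^{\otimes 2}$ in the statement is $(\varphi^{-n}w_i)(\zeta_{p^n} - 1)$ times a number of valuation less than
\[ 2(p^{-1} + p^{-3} + \cdots) = \frac{2p}{p^2 - 1} < 1. \]
Here $i = 1$ for odd $n$ and $i = 2$ for even $n$. Letting $n \to \infty$, we find that the coefficients of $w_1$ and $w_2$ have valuation greater than $-1$. They are unramified, so they are integral.

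Finally $Q^2h_1 - \varphi^2h_1 = w_2 + \varphi w_1$. The operator $Q^2 - \varphi^2$ is injective modulo $p$, because $p^2 - 1$ does not divide $2p - 2$. So $h_1$ and $h_2$ are integral.
\end{proof}

Now consider $\cO[G_m] = R_m/(\gamma - 1)$, whose characters have depth at most $1$. By Noether's theorem, the inverse different of $\Qp \otimes \QQ(\mu_{mp})$ is free over the integral group ring. Let $\vartheta$ be a generator. If $F$ is an abelian field which is tame at $p$, the group determinant formula gives
\begin{equation}\label{eq:resolvent}
\sum_{\chi \in \Gal(F/\QQ)^\wedge} v(\vartheta^\chi) = -\tfrac12 v(d_F).
\end{equation}

\begin{lemma}\label{lem:tame}
There is a linear map $\lambda: H^1(\Qp, W \otimes \cO[G_m](\theta)) \to \cO[G_m]$, with kernel $\Hf$, such that
\[ \exp^*_\chi = \vartheta^\chi\,(1 - \chi(p)^2)\, (\chi \circ \lambda) \]
for all characters $\chi$ of $\cO[G_m]$. It is surjective if $\psi_0$ is unramified at $p$.
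\end{lemma}

\begin{proof}
Suppose $\psi_0$ is ramified at $p$. Then $\chi(p) = 0$ and $\ker\exp^* = \Hf$, so we need only show that $\exp^*$ lands in the inverse different. Every class lifts to Iwasawa cohomology. The equation $\psi x = x$ gives $h_2 = \psi(Q^2h_1)$, which lies in $(p, X)$ because $Q^2 \equiv \varphi(X)X^{p-2} \bmod p$. By \eqref{eq:exp}, $\exp^*(x_1)$ is divisible by $(\zeta_p - 1)/p$, as required.

Otherwise we use Fontaine--Laffaille theory \cite[Lemma 4.5]{BK}. For $L/\Qp$ unramified, with Frobenius $\sigma$, we have $\Hf(L, W^*(1)) = D/(1 - \varphi)\cO_Ld_0$. Here $D = \cO_Ld_0 \oplus \cO_Ld_1$, the basis $(d_1, d_0)$ is dual to $(v_1, v_2)$, and $\varphi d_0 = pd_1$, $\varphi d_1 = p^{-1}d_0$. This quotient is identified with $\cO_Ld_1$. The exponential sends $ad_1$ to $(1 - \varphi)(ad_1) \equiv (a - \sigma^2a)d_1$. The result follows by local duality.
\end{proof}

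\subsection{Logarithm maps}\label{sect:log}

Write $\omega = v_\alpha + v_\beta$, where $\varphi v_\alpha = \alpha^{-1}v_\alpha$ and $\varphi v_\beta = \beta^{-1}v_\beta$. A local class $x \in \cH \otimes H^1_{\Iw}(V_pE \otimes V_pE)$ is a $\psi$-invariant analytic function of $X$ with values in $\mathbf{D}_{\mathrm{cris}}$. Let $Z(x)$ be its coefficient at $v_\alpha \otimes v_\beta$. If $y$ is a norm-compatible system of local units, let $l(y)$ be the logarithm of its Coleman series. We extend $l$ by $\cH$-linearity.

Both $Z$ and $l$ take values in the $p^{-1}$-eigenspace of $\psi$. This space contains no non-zero constants. So $\gamma - 1$ is injective on it, and so is $\nabla = (1 + X)\log(1 + X)\frac{d}{dX}$, which is a scalar multiple of $\log\gamma$. If $x$ takes values in the symmetric square, then for $n \ge 1$
\begin{equation}\label{eq:values}
(\varphi^{-n}Z(x))(\zeta_{p^n} - 1) = \exp^*(x_n)/\omega^{\otimes 2}, \qquad (\varphi^{-n}l(y))(\zeta_{p^n} - 1) = \log_p y_n.
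\end{equation}
The Kummer class of $y$ corresponds to the logarithmic derivative of its Coleman series. So, regarding $\Qp(1)$ as $\bigwedge^2 V_pE$, we have
\begin{equation}\label{eq:Zy}
Z(y) = \kappa\,\nabla l(y)
\end{equation}
for a constant $\kappa \in \Qp(\alpha)^\times$.

The operator $1 - \varphi/p$ maps the $p^{-1}$-eigenspace to $\ker\psi$, whose $\theta$-component is free over $\cH \otimes R_m$ on $\zeta_m(1 + X)$. In this way $Z$ and $l$ define maps $\Log$ and $\Col$ with values in $\cH \otimes R_m$. On the cohomology of $T$, the map $\Log$ factors through $W$.

\begin{lemma}\label{lem:Log}
Up to a unit of $R_m$, the map $\Log$ is pulled back from a map over the two-dimensional space of characters of $G_{\Qp}$. That map is surjective outside a discrete set of characters.
\end{lemma}

\begin{proof}
The construction is local, apart from the choice of the normal basis $\zeta_m$. Since $\lambda_1$ and $\lambda_2$ are coprime, $Z$ is the projection of the $(\varphi, \Gamma)$-module of $W$ onto a quotient of rank one over the Robba ring. Outside a discrete set of twists, the kernel of this projection has no $H^2$, and $1 - \varphi$ is bijective on the Iwasawa cohomology of the quotient \cite[\S\S 4.3, 6.2]{KPX}.
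\end{proof}

The operator $\gamma - 1$ maps all of $H^1_{\Iw}(\Zp(1))$ into the units. Define $K_m = \nu\Col((\gamma - 1)\bu_m) \in R_m$ and $K_m^0 = K_m/(\gamma - 1)$. After translating the basis by a group element, \eqref{eq:nu} and \eqref{eq:values} give
\begin{equation}\label{eq:K}
K^0_m(\chi) = p^{-n}\fg_{mp^n}(\bar\chi)\log_p u_{mp^n}^\chi \qquad (\chi \text{ of depth } n \ge 1).
\end{equation}
So $K_{m\ell} \mapsto (1 - \theta(\ell))K_m$ up to a unit. By Leopoldt's formula, $K_m^0(\chi) = -2mL_p(1, \bar\chi)$ for every $\chi \ne 1$ of level $m$, and this is non-zero by Brumer's theorem. By Ferrero--Washington \cite{FW}, we have $K_m \notin \fp$.

\section{The Euler system}\label{sect:ES}

\subsection{Beilinson--Flach classes}

Fix $c > 1$ prime to $6Np$, and consider levels prime to $c$. Put $\fc = c^2 - \theta(c)^{-2} \in R_m \smallsetminus \fp$.

For $M \ge 3$ let $M' = M^2\gcd(M, N)$. The map $z \mapsto (z, z + 1/M)$ sends the modular curve of level $\Gamma_1(M') \cap \Gamma_0(N)$ to $Y_0(N)^2$. Pushing forward the Siegel unit ${}_cg_{0, 1/M'}$ gives a motivic class over $\QQ(\mu_M)$, as in \cite[\S 2.7]{LLZ}. Since $E[p]$ is irreducible, it projects to an integral class
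\[ \mathrm{BF}_M \in H^1(\ZZ[\mu_M, 1/MNp], T_pE \otimes T_pE). \]
Let $\epsilon_M$ be its image under the Weil pairing. This is the Kummer class of an element of $\QQ(\mu_M)^\times \otimes \QQ$. Interchanging the two factors shows that for even $\chi$ the symmetric part of $\mathrm{BF}_M^\chi$ is zero \cite[Corollary 4.1.3]{LZ19}.

\begin{remark}\label{rem:level}
The papers \cite{LLZ, LZ16, LZ19, BLLV} use a Siegel unit of level $M^2N$, which loses Euler factors at $N$. Our classes are obtained by running their construction at tame level $\gcd(M, N)$, and pulling every modular curve back along $Y_0(N/\gcd(M, N)) \to Y(1)$. The isogenies in the construction have degree prime to this extra level structure. So the symmetry, the norm relations at $p$, and the congruences of \cite[\S 3]{LZ16} all pull back. The results of \cite{LZ16} quoted below use only these properties and the motivic origin of the classes.
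\end{remark}

\begin{proposition}\label{prop:units}
After normalising the classes $\mathrm{BF}_M$ as described in the proof, the following holds. For every character $\chi \ne 1$ of $R_m$ of depth $n \ge 0$, and $M = mp^n$,
\[ \epsilon_M^\chi = \fc(\chi)\,\fg_M(\bar\chi)\,\cL_M(\chi)\cdot u_M^\chi. \]
\end{proposition}

\begin{proof}
The Weil pairing is represented on $E \times E$ by the form $\pm(\omega_1 \wedge \bar\omega_2 - \bar\omega_1 \wedge \omega_2)/\int\omega \wedge \bar\omega$. We integrate this form against the logarithm of the Siegel unit, apply Kronecker's limit formula, and unfold, as in \cite[\S 4.3]{LLZ}. The result is
\begin{gather*}
\log|\epsilon_M^\chi| = c_0\,\fc(\chi)\,D_M'(0), \\
D_M(s) = \prod_{\ell \mid N,\ \ell \nmid M}\frac{\bar\chi(\ell)}{1 - \chi(\ell)\ell^{-s}} \cdot L_{MN}(\chi^2, 2s)\sum_{k \ge 1}\frac{a_k^2\,\fg_M(\bar\chi, k)}{k^{1+s}}.
\end{gather*}
The constant $c_0$ is, up to sign, a power of $2$ times the square of the Manin constant. The first product is the usual correction at the primes where the Eisenstein series is spherical; it comes from the invariance of $f \otimes f$ under the Atkin--Lehner involution. We translate $\mathrm{BF}_M$ by a Galois element to remove the factors $\bar\chi(\ell)$, and divide it by the $p$-unit $-c_0/4$.

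If $\chi$ has conductor $M$, then $D_M(s) = \fg_M(\bar\chi)L(\Sym^2E \otimes \chi, 1 + s)L(\chi, s)$. Since $L(\chi, 0) = 0$ and $L'(\chi, 0) = -\frac14\log|u_M^\chi|$, the two sides of the asserted formula have the same image under $\log|\cdot|$. By Baker's theorem, this map is injective on $\overline{\QQ} \otimes (\QQ(\mu_M)^+)^\times$. So they are equal.

Suppose $\chi$ is unramified at a prime $\ell \mid m$. Then $\fg_M(\bar\chi, k)$ is $\bar\chi(\ell)\fg_{M/\ell}(\bar\chi, k)$ times $\ell - 1$ or $-1$, according as $\ell$ divides $k$ or not. Hence $\epsilon_M^\chi = -\bar\chi(\ell)P'_\ell(\chi(\ell))\epsilon_{M/\ell}^\chi$, where
\[ P'_\ell = \ell(1 - X)P_\ell - (\ell - 1)(1 - X^2) \quad (\ell \nmid N), \qquad P'_\ell = (1 - X)^2 \quad (\ell \mid N). \]
The asserted formula requires $(1 - X)P_\ell$ in place of $P'_\ell$, and these polynomials are congruent modulo $\ell - 1$. As in \cite[Lemma 9.6.1]{Ru}, we correct the difference by adding to $\mathrm{BF}_M$ a combination of the classes $\mathrm{BF}_{M/m'}$ with $1 < m' \mid m/m_0$. The coefficients are $p$-integral polynomials in Frobenius elements, and are independent of $n$.
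\end{proof}

\begin{theorem}[Loeffler--Zerbes]\label{thm:LZ}
There are classes $x_m \in \cH \otimes H^1(C_m)$ and $y_m \in \cH \otimes H^1(C_m^{(1)})$, with coefficients in $\Qp(\alpha)$, which have the following properties.
\begin{enumerate}[(i)]
\item Their coordinates are $O(\log\gamma)$, with a constant independent of $m$.
\item For $n \ge 1$, the $n$-th layer of $x_m + y_m$ is $p^{-n}$ times the analogue of $\mathrm{BF}_{mp^n}$ for the $p$-stabilisations $(f_\alpha, f_\beta)$. If $\chi$ has depth $n \ge 2$, its $\chi$-component is $p^{-n}\mathrm{BF}_{mp^n}^\chi$.
\item $Z(x_m + y_m) = 0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Specialise the class of \cite[Theorem 5.4.2]{LZ16} at $(f_\alpha, f_\beta)$, which has total slope $1$. Normalise it as above, and take its symmetric and alternating parts. They are unramified outside $p$ by \cite[Proposition 2.4.4]{LZ16}.

Part (i) is \cite[Propositions 2.3.3 and 2.4.7]{LZ16}. For $y_m$ the descent from $\QQ(\mu_{mp^\infty})$ introduces no denominator, since complex conjugation acts on $\Zp(1) \otimes \theta$ by $-1$. Part (ii) is the defining property of the class, together with the comparison of $p$-stabilisations in \cite[\S 3]{BLLV}. Part (iii) is \cite[Theorem 7.1.2]{LZ16}, which states that the class vanishes in the tensor product of the two rank one quotients of the triangulations.
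\end{proof}

The computation of Proposition \ref{prop:units} also applies to $(f_\alpha, f_\beta)$, with $a_{p^j}^2$ replaced by $(\alpha\beta)^j = p^j$. This changes nothing if $\chi$ has depth $1$. If $\chi$ has depth $0$, the factor of $D_{mp}(s)$ at $p$ becomes $\bar\chi(p)(pX - 1)/(1 - X)$, where $X = \chi(p)p^{-s}$. So for $\chi \ne 1$ we have
\begin{equation}\label{eq:lowdepth}
y_m^\chi = p^{-1}\epsilon_{mp}^\chi \quad (\text{depth } 1), \qquad y_m^\chi = \left(1 - \tfrac{\bar\chi(p)}{p}\right)P_p(\chi(p))\,\epsilon_m^\chi \quad (\text{depth } 0).
\end{equation}

\subsection{Regulator formulae}

\begin{proposition}\label{prop:zprime}
There are an integer $a$ independent of $m$, and classes $z'_m \in p^{-a}H^1(C_m)$, such that
\begin{equation}\label{eq:recip}
Z(z'_m) = l\big((\gamma - 1)y_m\big).
\end{equation}
\end{proposition}

\begin{proof}
By symmetry and Theorem \ref{thm:LZ}(ii), $x_m$ vanishes at all characters of depth at least $2$. So we can write $(\gamma - 1)x_m = -\kappa\nabla z'_m$. By (i), the coordinates of $z'_m$ are bounded uniformly in $m$. By (iii) and \eqref{eq:Zy}, the two sides of \eqref{eq:recip} agree after applying $\nabla$, so they are equal.

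To remove $\alpha$ from the coefficients, replace $z'_m$ and $y_m$ by their components along $1$ in the basis $(1, \alpha)$. This preserves \eqref{eq:recip} and the formulae for $y_m^\chi$.
\end{proof}

\begin{definition}
Put $z_m = z'_m/\fc K_m \in H^1(C_m) \otimes \operatorname{Frac} R_m$. Define $H_m \in \operatorname{Frac} R_m$ by $z_m = H_mb_m$.
\end{definition}

Our goal is to show that $H_m$ is a unit of $R_m$. Combining \eqref{eq:values}, \eqref{eq:K}, \eqref{eq:recip} and Proposition \ref{prop:units}, we obtain
\begin{equation}\label{eq:interp}
\exp^*_\chi(z_m) = \cL_{mp}(\chi) \qquad \text{if $\chi$ has depth at least $2$ and } K_m(\chi) \ne 0.
\end{equation}
This covers all but finitely many $\chi$, and so it determines $z_m$. Hence $z_m$ is independent of $c$, and $z_{m\ell} \mapsto P_\ell(\theta(\ell))z_m$. By \eqref{eq:bnorm}, $H_{m\ell} \mapsto H_m$ up to a unit.

Since $H^1(C_m^{(1)})$ is torsion-free of rank one, \eqref{eq:recip} also gives
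\begin{equation}\label{eq:y}
y_m = \nu\,\fc\,H_m\Log(b_m)\cdot\bu_m.
\end{equation}
The factor $K_m$ does not occur in this identity. This is what will allow us to remove it.

\begin{proposition}\label{prop:mu}
The image of $z_m$ in the local cohomology of $W$ lies in $H^1(\Qp, W \otimes \theta)_\fp$.
\end{proposition}

\begin{proof}
Consider the complex $R\Gamma(\ZZ[1/mNp], \Zp(1) \otimes \theta)$, whose basic class is a multiple of $\bu_m$. By \cite{FW} its $H^2$ vanishes at $\fp$, so one of its maximal minors $J$ lies outside $\fp$. By Cramer's rule, $J\epsilon_{mp^n} \in R_mu_{mp^n}$ for all $n \ge 1$.

For $n \ge 2$, the element $\exp^*(x_n) - p^{-1}\exp^*(x_{n-1})$ is the projection of $\exp^*(x_n)$ to the characters of depth $n$. Take $x = Jz'_m$. By \eqref{eq:recip} and Theorem \ref{thm:LZ}(ii), $p^n$ times this projection is an $R_m$-multiple of the same projection of $\log_p((\gamma - 1)u_{mp^n})$. The latter is integral, being a value of the integral power series $(1 - \varphi/p)\,l((\gamma - 1)\bu_m)$.

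By Lemma \ref{lem:integral}, the image of $Jz'_m$ is integral. Since $J\fc K_m \notin \fp$, the result follows.
\end{proof}

\section{Bounding the Selmer group}\label{sect:bound}

\subsection{Setup}

Let $m$ be a level with a prime factor $q \nmid m_0N$. Let $R'$ be the quotient of $R_m$ by the norm element of $G_q$. Choose $\iota_q$ in an inertia group at $q$ so that $\theta(\iota_q)$ generates $G_q$. Then $\rho(\iota_q) = 1$, and at every point of $R'[1/p]$ the value of $\theta(\iota_q)$ is a non-trivial $p$-power root of unity.

Let $B$ be either $R'$ or a \emph{disc}. By a disc we mean a ring $\cO'[[U]]$, made into an $R'$-algebra by a character of $G_m$ and by $\gamma \mapsto 1 + \varpi U$. Here $\cO'$ is the ring of integers of a finite extension of $\cO[1/p]$, and $\varpi$ is a uniformiser. The discs cover all points of $R'[1/p]$.

All limits are taken along a fixed non-principal ultrafilter on $\mathbf{N}$. A \emph{limit prime} is a sequence of primes $\ell_n \equiv 1 \bmod p$ which tends to $1$ in $\Zp$. Take limit primes $(\ell_{1,n}), \dots, (\ell_{h,n})$, distinct and prime to $cmN$ for each $n$, and put $m_n = m\prod_i\ell_{i,n}$. Choose generators $1 + t_i$ of the groups $G_{\ell_{i,n}}$, and put
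\[ R = B[[t_1, \dots, t_h]]. \]
Each finite quotient of $R$ is a quotient of $B \otimes_{R_m} R_{m_n}$ for almost all $n$. So any sequence of matrices of bounded size over these rings has a limit over $R$.

The number of primes dividing $m_n$ is fixed, so the minimal models of our global and local complexes have bounded size. We therefore obtain limit complexes, localisation maps, and elements $b$, $\bu$, $K$, $z'$. If $B$ is a disc, we also obtain $y$ and $\Log$. The elements $z'$, $y$ and $\Log$ are defined over $R[1/p]$, by the uniform bounds above. The identities of \S\ref{sect:ES} pass to the limit after clearing denominators.

Over a finite quotient of $R$, the cohomology of a limit complex is the ultraproduct of the cohomology groups at the levels $m_n$. So Poitou--Tate duality holds over these quotients, and over their inverse limits. Likewise $\rho$ and $\theta$ give representations of the abstract group $\cG = G_\QQ^{\mathbf{N}}$. Taking limits of cocycles embeds $H^1$ in the cohomology of $\cG$.

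Let $\tau \in \cG$ satisfy $\det\rho(\tau) = 1$. By Chebotarev's theorem, applied for each $n$, there is a new limit prime whose Frobenius agrees with $\tau$ under $\rho$, under $\theta$, and under any given finite set of cocycles. Its Euler factors are
\[ \wp_1 = 1 - \theta(\tau), \qquad \wp_3 = \det(1 - \theta(\tau)\tau \mid T). \]
If $t$ is the new variable, then setting $t = 0$ has the following effect, up to units:
\begin{equation}\label{eq:restrict}
b \mapsto \wp_3b, \qquad \bu \mapsto \wp_1\bu, \qquad K \mapsto \wp_1K, \qquad z' \mapsto \wp_1\wp_3z', \qquad y \mapsto \wp_1\wp_3y.
\end{equation}

\begin{definition}
A \emph{family} is a list of $h \ge 0$ limit primes such that, as each one is added, $\wp_1\wp_3$ is a non-zero-divisor.
\end{definition}

In a family, $b$, $\bu$ and $K$ have zero annihilator. So $H = z'/\fc Kb$ is defined in $\operatorname{Frac} R$. Setting $t_h = 0$ recovers the previous $H$, up to a unit.

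\subsection{Choosing useful primes}

We consider three matrices over a family:
\begin{enumerate}[(I)]
\item the differential of the limit of the $C_{m_n}$;
\item the differential of the limit of the $C^{(1)}_{m_n}$;
\item the matrix (I) with one extra row, given by a linear form $\cF$ on $H^1(\Qp, W \otimes \theta)$.
\end{enumerate}
The last matrix is square, with determinant $\pm\cF(b)$. The \emph{corank} of a matrix at a prime of $R$ is the dimension of its cokernel over the residue field.

A \emph{point} $\fx$ is a local homomorphism from $R$ to the ring of integers of a local field, of either characteristic. Let $V$ be the representation $T \otimes \theta$ over this field, or $\Zp(1) \otimes \theta$ in case (II). It is absolutely irreducible. We call $\fx$ \emph{good} if:
\begin{itemize}
\item the local $H^2$ of $V$ vanishes at the primes dividing $mp$ and at the limit primes;
\item in characteristic $p$, all the local cohomology of $V$ vanishes at the primes dividing $N$;
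\item some element of $\cG$ with scalar image under $\rho$ acts non-trivially on both $V$ and $V^*(1)$;
\item in case (III), $\cF$ is non-zero at $\fx$.
\end{itemize}
At a good point, Poitou--Tate duality identifies the cokernel with the dual of a Selmer group $S^*$ for $V^*(1)$.

\begin{lemma}\label{lem:prime}
Let $\fx$ be a good point of corank $r \ge 1$, and let $w \ne 0$ lie in the kernel at $\fx$. Let $\tau \in \cG$ satisfy $\det\rho(\tau) = 1$, and suppose that $1$ is a simple eigenvalue of $\tau$ on $V$. Put $\wp = \wp_1$ in case (II), and $\wp = \wp_3$ otherwise.

Then there is a limit prime, with the same Euler factors as $\tau$, for which the new matrix has corank $r$ at $(\fx, t = 0)$. In the local ring at that point, the ideal defining the locus of corank $r$ contains an element of the form $t + a\wp$. In cases (I) and (II), if $w$ lifts to the kernel over $R$, then this ideal contains $t$.
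\end{lemma}

\begin{proof}
Choose $w^* \ne 0$ in $S^*$, and let $\cN \subset \cG$ be the kernel of $(\rho, \theta)$. A central element of $\cG/\cN$ acts non-trivially on $V$ and $V^*(1)$, so $w$ and $w^*$ restrict to non-zero homomorphisms on $\cN$. By irreducibility, their images span $V$ and $V^*(1)$.

So the elements $g \in \tau\cN$ with $w(g) \in (\tau - 1)V$ lie in a coset of a subgroup of index at least $p$, and the same is true for $w^*$. Choose $g$ outside both cosets, and a limit prime with Frobenius $g$. Then $w$ and $w^*$ have non-zero localisations at this prime.

By Poitou--Tate duality, the new cokernel surjects onto the local $H^2$ at the new prime, which has dimension $1$. The kernel of this surjection is dual to the subspace of $S^*$ with trivial localisation, which has dimension $r - 1$. So the new corank is $r$. Over the local ring we may therefore choose a model with $r$ rows and all entries in the maximal ideal. These entries generate the ideal in the statement.

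Since $\ell_n \to 1$, the local complex at the new prime is the Koszul complex of two commuting operators, given by inertia and Frobenius. As the eigenvalue $1$ is simple, it is equivalent over the local ring to the Koszul complex of $(t, \wp)$. The localisation map is surjective in degree $2$. So we may take one row of our matrix to be $t\phi - \wp\phi'$, where the linear forms $\phi$ and $\phi'$ are the Frobenius and inertia components of the localisation map in degree $1$.

Let $\tilde w$ be any lift of $w$. Then $\phi(\tilde w)$ is a unit, which gives the element $t + a\wp$. If $w$ lifts to a class over $R$, choose $\tilde w$ to represent this class modulo $t$. Then $t\phi(\tilde w) - \wp\phi'(\tilde w)$ is divisible by $t$. As the class is unramified at the new prime, we may take $\phi'(\tilde w)$ to be divisible by $t$ too. Since $\wp$ vanishes at $\fx$, our element is $t$ times a unit.
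\end{proof}

\subsection{Removing junk factors}

\begin{proposition}\label{prop:char0}
Let $B$ be a disc. In every family, the elements
\[ \mathrm{(I)}\ \ z'/b, \qquad \mathrm{(II)}\ \ y/\bu, \qquad \mathrm{(III)}\ \ \fc H \]
lie in $R[1/p]$.
\end{proposition}

\begin{proof}
By the norm relations, we may assume that $\theta$ is ramified over $B$ at every prime dividing $m$. We prove the three statements in order, using the matrices with the same labels, and taking $\cF = \Log$ in case (III).

By a divisor we mean an irreducible divisor of the regular ring $R[1/p]$. Along a polar divisor the corank is positive. In cases (I) and (II) this holds because the basic class generates the kernel wherever the corank is zero. In case (III) it follows from (II) and \eqref{eq:y}. Suppose that there is a pole in some family.

\emph{Step 1: two free variables.} Choose $g_0$ in the commutator subgroup of $G_\QQ$ which moves $p^{1/p}$. Add two limit primes with Frobenius $\iota_qg_0$. Their Euler factors are non-zero constants, since no quadratic extension of $\Qp$ contains $\mu_p$. Call the new variables $s, s'$, and let $\iota, \iota' \in \cG$ be inertia elements with $\theta(\iota) = 1 + s$ and $\theta(\iota') = 1 + s'$.

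As $p$ is not a $p$-th power modulo the new primes, the family now maps smoothly to the space of characters of $G_{\Qp}$. The local $H^2$ at a limit prime is supported where both its variable and its Euler factor vanish. With Lemma \ref{lem:Log}, this shows that the points of characteristic $0$ are good outside codimension $2$, in this family and in all larger ones.

Call a divisor $D$ \emph{spread} if some fibre $\{(s, s') = \text{const} \in (p\Zp)^2\}$ meets $D$ without being contained in it. By Weierstrass preparation, $D$ is then locally finite and surjective over a polydisc having $s$ and $s'$ among its coordinates. So $D$ meets all nearby fibres, and its points with $s, s' \in p\Zp \smallsetminus \{0\}$ are Zariski dense. Any divisor of a larger family which contains $D$ is again spread, since it cannot contain all these fibres.

Our pole lies on a polar divisor of the enlarged family. That divisor is spread, because the denominators do not vanish identically on $s = s' = 0$. Among all spread polar divisors of all larger families, choose $D$ with the least corank $r \ge 1$. Let $\fx \in D$ be a good point of corank $r$, with $s(\fx), s'(\fx) \in p\Zp \smallsetminus \{0\}$. We may take $\fx$ outside any given proper closed subset of $D$.

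Below, $\tau_0$ denotes an element of the closed commutator subgroup of $G_\QQ$. Thus $\theta(\tau_0) = 1$, and $\rho(\tau_0)$ can be any element of $\SL_2(\Zp)$.

\emph{Step 2: cases (I) and (II).} The kernel over $R$ is generated by a vector $w$ with coprime entries, so we may assume $w(\fx) \ne 0$. Choose $(e, e') \in \Zp^2 \smallsetminus \{0\}$ such that $(1 + s)^e(1 + s')^{e'}$ has value $1$ at $\fx$. Take $\tau = \tau_0\iota^e\iota'^{e'}$, with $\rho(\tau_0) = \diag(2, \frac12)$.

The function $\theta(\tau)$ is non-constant on $D$, so neither Euler factor vanishes on $D$. Apply Lemma \ref{lem:prime}. By \eqref{eq:restrict}, the new family has a polar divisor $D'$ containing $D$. It is spread and passes through $\fx$, so its corank is $r$ by minimality. By the lemma, $D'$ is the divisor $t = 0$. But the corank along $t = 0$ is zero, by \eqref{eq:restrict}. This is a contradiction.

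\emph{Step 3: case (III).} Put $s_0 = s(\fx)$. Since $K \ne 0$, we may assume that $s - s_0$ does not divide $K$. Take $\tau = \tau_0\iota$, with $\rho(\tau_0) = \diag\big((1 + s_0)^{-1/2}, (1 + s_0)^{1/2}\big)$. The eigenvalues of $\tau$ on $V$ are $1$, $1 + s_0$ and $(1 + s_0)^2$. So $\wp_3$ is a unit times $s - s_0$ near $\fx$, while $\wp_1 = -s$ is a unit there.

Apply Lemma \ref{lem:prime}. As before we find a polar divisor $D' \supset D$ of corank $r$. The element $t + a\wp_3$ vanishes on $D'$ and is a regular parameter at $\fx$, so it is a local equation for $D'$. Hence $D'$ contains the locus $t = s - s_0 = 0$.

By (I), the function $\fc KH$ has no poles, so the new $K$ vanishes on $D'$. Setting $t = 0$, we see that the old $K$ vanishes on $s = s_0$. This is a contradiction.
\end{proof}

\subsection{Integrality}

\begin{theorem}\label{thm:integral}
For every level $m$, we have $H_m \in R_m$.
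\end{theorem}

\begin{proof}
\emph{Step 1.} Suppose first that $m$ has a prime factor $q$ as above. We show that the image of $\fc H_m$ in $\operatorname{Frac} R'$ lies in $R'$.

Take $B = R'$. By Proposition \ref{prop:char0}, we have $\fc H \in R[1/p]$ in every family. Apply the same proposition at the level $m_n$ with $h = 0$, and combine it with Proposition \ref{prop:mu}. This shows that $\fc z_{m_n}$ has integral image in the local cohomology of $W$ over $R' \otimes_{R_m} R_{m_n}$.

Choose a surjective linear form $\cF$ on $H^1(\Qp, W \otimes \theta)$, and lift it each time the family is enlarged. In the limit we obtain $\fc H\cF(b) \in R$. So it suffices to find a family with $\cF(b) \notin \fp R$. For then $\cF(b)$ is a non-zero-divisor modulo $p$, so $\fc H \in R$, and we can set all the $t_i$ to zero.

Let $k$ be the residue field of $\cO$. Consider the points $R \to k[[\gamma - 1]]$ which kill $\fp$ and send $t_i$ to $(\gamma - 1)^{j_i}$, where $1 \ll j_1 \ll j_2 \ll \cdots$. At such a point $\theta$ is ramified at each limit prime. It has infinite order on the decomposition groups at the primes dividing $mNp$, and on an element of $G_\QQ$ with $\rho = 1 + p$. So these points are good.

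Suppose the matrix (III) has corank $r \ge 1$ at such a point $\fx$. Apply Lemma \ref{lem:prime} with $\tau = \tau_0\iota_q$ and $\rho(\tau_0) = \diag(2, \frac12)$. The Euler factors are units of $R[1/p]$, so we obtain a family. On the $t$-line through $\fx$ we have $\wp_3 = 0$, so the generic corank along this line is less than $r$. The same is then true at $t = (\gamma - 1)^j$ for large $j$. Repeating this, we reach corank $0$, and then $\cF(b) \notin \fp R$.

\emph{Step 2.} As $c$ varies, the elements $\fc$ lie in no common height one prime of $R'$. Indeed $\fc \notin \fp$, and at a common zero of characteristic $0$ the character $\theta^2$ would be unramified at $q$. Since $R'$ is Cohen--Macaulay, the image of $H_m$ lies in $R'$.

\emph{Step 3.} Now let $m$ be arbitrary, and choose a prime $q \equiv 1 \bmod p^n$ not dividing $cmN$. By Step 2 at level $mq$, the class $p^az'_{mq}$ is a multiple of $p^a\fc K_{mq}b_{mq}$ over $R'$.

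Reduce along $R' \to R_m/p^n$. Both sides acquire the factor $(1 - \theta(q))P_q(\theta(q))$, which lies outside $\fp$ and can be cancelled. So $p^az'_m$ is a multiple of $p^a\fc K_mb_m$ modulo $p^n$. As $a$ is independent of $n$, we conclude that $H_m \in R_m$.
\end{proof}

\begin{corollary}\label{cor:interp}
We have $z_m \in H^1(C_m)$, and $\exp^*_\chi(z_m) = \cL_{mp}(\chi)$ for every character $\chi$ of $R_m$. Theorem \ref{thmA} holds.
\end{corollary}

\begin{proof}
By the norm relations, we may assume that $\chi$ has level $m$. If its depth is at least $2$, use \eqref{eq:interp}. If $\chi = 1$, both sides vanish, by Lemma \ref{lem:tame}.

In the remaining cases $\bu_m$ is a local unit at $p$, and by \eqref{eq:y} so is $y_m$. We may therefore cancel $\gamma - 1$ from \eqref{eq:recip}, which gives
\[ \fc(\chi)K_m^0(\chi)\exp^*_\chi(z_m) = \log_py_m^\chi. \]
The result follows from \eqref{eq:lowdepth} and Proposition \ref{prop:units}. In depth $1$ we use \eqref{eq:K}. In depth $0$ we use Leopoldt's formula $K_m^0(\chi) = (1 - \bar\chi(p)/p)\,\fg_m(\bar\chi)\log_pu_m^\chi$.

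Each local factor of $\Lambda_F$ is a quotient of some $R_m$, where every prime factor of $m$ divides $M$. We define $z_F$ on this factor as the image of $z_m\prod P_\ell(\theta(\ell))$, the product being over the primes $\ell \mid M$ with $\ell \nmid mp$. It is unique because $H^1$ is torsion-free of rank one.
\end{proof}

\section{The reverse inequality}\label{sect:lower}

In this section $F$ and $\Sigma$ are as in Theorem \ref{thmC}(ii).

\subsection{Descent}

We work over $\cO[G_m]$. Put $\sigma = \theta(p)$ if $\psi_0$ is unramified at $p$, and $\sigma = 0$ otherwise. Let $C_m^{\mathrm{f}}$ be the fibre of the map
\[ C_m \otimes \cO[G_m] \longrightarrow \Big(\cO[G_m] \oplus \big[\cO[G_m] \xrightarrow{1 + \sigma} \cO[G_m]\big]\Big)[-1]. \]
The first component is $\lambda$. The second is the residue map on the cohomology of $\Zp(1)(\eta)$, or zero if $\sigma = 0$. Together they are injective on $H^1/\Hf$ and bijective on the local $H^2$.

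So $C_m^{\mathrm{f}}$ is represented by a square matrix. The basis of $\det^{-1}C_m$ defining $b_m$ singles out its determinant $\Delta_m$, and $(1 + \sigma)\Delta_m = \lambda(b_m)$. For $\chi$ of depth at most $1$ and level $m$, we write $H(\chi)$ and $\Delta(\chi)$ for $H_m(\chi)$ and $\Delta_m(\chi)$.

\begin{proposition}\label{prop:descent}
If $\chi \ne 1$ has depth at most $1$, then $\cL(\chi) = \vartheta^\chi H(\chi)\Delta(\chi)$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:interp} and Lemma \ref{lem:tame}, this holds after multiplication by $P_p(\chi(p))$. So we may assume that $\chi(p) = \pm 1$. Let $m$ be the conductor of $\chi$.

Choose a prime $q$ which splits in $\QQ(E[p^n])$, such that $\chi(q) \ne 1$ and $p$ is not a $p$-th power modulo $q$. This is possible because $\SL_2(\Zp)$ is perfect and $\chi$ is unramified at $p$. For every character $\xi \ne 1$ of $G_q$ we have $\chi\xi(p) \ne \pm 1$, so the proposition holds for $\chi\xi$.

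By \eqref{eq:nu}, there is an element $\Theta \in \Zp[\chi][G_q]$ whose value at each $\xi$ is
\[ \fg_{mq}(\bar\chi\bar\xi)\,\vartheta^{\chi\xi}\,(H_{mq}\Delta_{mq})(\chi\xi). \]
By Proposition \ref{prop:units}, the class $\epsilon_{mq} - \fc\Theta u_{mq}$ vanishes at $\chi\xi$ for all $\xi \ne 1$. This class is a vector in a free $\Zp[\chi][G_q]$-module. So it is a multiple of the norm element, and its value at $\xi = 1$ is divisible by $p^n$. Up to a unit, that value is
\[ \fc(\chi)\,(1 - \chi(q))\,P_q(\chi(q))\,\big(\cL(\chi) - \vartheta^\chi H(\chi)\Delta(\chi)\big)\,u_m^\chi. \]
Here $P_q(\chi(q)) \equiv (1 - \chi(q))^3 \bmod p^n$, and $u_m^\chi \ne 0$ is independent of $q$. Now let $n \to \infty$.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\len\Sel^\Sigma(F) \le v(\cL_F^\Sigma) - \sum_{\chi \ne 1}v(H(\chi))$, where $\chi$ runs over the characters of $\Gal(F/\QQ)$.
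\end{proposition}

\begin{proof}
Form the analogue of $C^{\mathrm{f}}_m$ over $\Zp[\Gal(F/\QQ)]$, with $j_*T$ replaced by its extension by zero at $\Sigma$. By Poitou--Tate duality, the length of its $H^2$ is at least that of $\Sel^\Sigma(F)$. Equality holds for $F = \QQ$, since $\lambda$ is then surjective.

We compare the determinant of this complex at $\chi$ with $\Delta(\chi)$. A prime of $\Sigma$ at which $\chi$ is ramified contributes a unit, by the local Euler characteristic formula. Any other $\ell \in \Sigma$ contributes $\det(1 - \mathrm{Frob}_\ell \mid T^{I_\ell} \otimes \chi)$, which up to a unit is the inverse Euler factor of $L(\Sym^2E \otimes \bar\chi, 2)$. Hence
\[ \len\Sel^\Sigma(F) \le \sum_\chi v(\Delta(\chi)) + v\left(\frac{L^\Sigma(\Sym^2E/F, 2)}{L(\Sym^2E/F, 2)}\right), \]
with equality for $F = \QQ$.

By the theorems of Wiles and Taylor--Wiles, and Hida's formula for the congruence number, we have $\len\Sel^\Sigma(\QQ) = v(\cL_\QQ^\Sigma)$; see \cite[\S\S 3--4]{DDT} or \cite{DFG}. So $v(\Delta(1)) = v(\cL(1))$. The result now follows from Proposition \ref{prop:descent}, \eqref{eq:resolvent} and \eqref{eq:FE}.
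\end{proof}

\subsection{Congruences between Hilbert modular forms}

\begin{lemma}\label{lem:flat}
Let $L/\Qp$ be a finite extension with ramification index at most $p - 1$. Suppose that an extension of $E[p^n]$ by itself, as $(\ZZ/p^n)[G_L]$-modules, is finite flat. Then its class lies in the image of $\Hf(L, \operatorname{End}T_pE)$.
\end{lemma}

\begin{proof}
The group scheme $E[p^n]$ is connected with connected dual, so it is the only finite flat model of its generic fibre \cite[\S 3.3]{Ra}. Hence our extension comes from an exact sequence of group schemes.

We pass to Breuil--Kisin modules \cite[\S 2.3]{Ki06}, with Eisenstein polynomial $\mathsf{E}$. The Frobenius matrix of $E[p^\infty]$ has the form $\Phi = P_1\diag(1, \mathsf{E})P_2$, with $P_1$ and $P_2$ invertible. That of the extension is $\left(\begin{smallmatrix}\Phi & \Psi\\ 0 & \Phi\end{smallmatrix}\right)$, for a matrix $\Psi$ modulo $p^n$. Its cokernel is killed by $\mathsf{E}$ exactly when $\mathsf{E}$ divides the lower right entry of $P_1^{-1}\Psi P_2^{-1}$. We can lift $\Psi$ to characteristic $0$ while preserving this condition. This gives a crystalline extension of $T_pE$ by itself which lifts the given one.
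\end{proof}

\begin{theorem}\label{thm:lower}
We have $\len\Sel^\Sigma(F) \ge v(\cL_F^\Sigma)$.
\end{theorem}

\begin{proof}
Adding a prime to $\Sigma$ increases the left side by at most the valuation of the inverse Euler factor \cite[Proposition 1.6]{Wi}. So we may enlarge $\Sigma$. We assume that it contains $3$, and a prime lying below a place of $F$ whose norm is not $1$ modulo $p$.

\emph{Cohomology.} Let $\mathfrak{n}$ be the product of the squares of the primes $\mathfrak{l}$ of $F$ above $\Sigma$, and put
\[ Y = \PGL_2(F)\backslash\PGL_2(\mathbf{A}_F)/K_0(\mathfrak{n})\,\mathrm{PSO}(2)^d. \]
By the choice of $\Sigma$, this is an orbifold with stabilisers of order prime to $p$. Let $\Pi$ be the base change of $f$ to $F$.

Localise $H^d(Y, \Zp)$ at the maximal ideal which is attached to $\Pi$ and contains all the $U_{\mathfrak{l}}$, and divide by the torsion. Let $\mathbf{M}^\pm$ be the part on which each of the $d$ reflections acts by $\pm 1$. The ideal is non-Eisenstein, so these lattices are cuspidal and agree with their compactly supported versions. Poincar\'e duality, twisted by the Atkin--Lehner involution $w_{\mathfrak{n}}$, gives a perfect Hecke-equivariant pairing between $\mathbf{M}^+$ and $\mathbf{M}^-$. The $\Pi$-part of $\mathbf{M}^\pm$ has rank one. Let $\delta^\pm$ be a rational generator of it.

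Let $\phi \in \Pi$ be the holomorphic vector of level $\mathfrak{n}$ killed by the $U_{\mathfrak{l}}$. Normalise it so that its Whittaker function is $ye^{-2\pi y}$ at each real place, and takes the value $1$ at a generator of the inverse different at each finite place. Write the two components of the class of $(2\pi i)^d\phi\prod_j dz_j/y_j$ as $\Omega_F^\pm\delta^\pm$.

\emph{The pairing.} The local pairing of $\phi$ with $w_{\mathfrak{n}}\phi$ at each $\mathfrak{l} \mid \mathfrak{n}$ is a $p$-unit. Put $e_\Sigma = \prod_{\mathfrak{l} \mid \mathfrak{n}}(1 + \mathrm{N}\mathfrak{l}^{-1})$. Rankin's method and Siegel's volume formula give
\[ \frac{1}{\operatorname{vol}Y}\int_Y\phi\cdot\overline{w_{\mathfrak{n}}\phi} \doteq \frac{L^\Sigma(\Sym^2E/F, 2)}{\pi^{2d}\,d_F^{1/2}\,\zeta_F(2)\,e_\Sigma}, \qquad \operatorname{vol}Y \doteq \pi^{-d}d_F^{3/2}\zeta_F(2)\,e_\Sigma. \]
Therefore
\begin{equation}\label{eq:pairing}
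\langle\delta^+, \delta^-\rangle \doteq \frac{d_F\,L^\Sigma(\Sym^2E/F, 2)}{\pi^d\,\Omega_F^+\Omega_F^-}.
\end{equation}

\emph{The periods.} Let $\chi$ be a Dirichlet character of $3$-power conductor and sign $\pm$. Integrate $\delta^\pm$ against $\chi \circ \mathrm{N}_{F/\QQ}$ over the usual translate of the diagonal torus. This is a locally finite cycle with integral coefficients, and the Gauss sums at $3$ are $p$-units. So $L^\Sigma(E/F, \chi, 1)/\Omega_F^\pm$ is $p$-integral.

Now $L^\Sigma(E/F, \chi, 1) = \prod_\psi L^\Sigma(E, \psi\chi, 1)$, where $\psi$ runs over the characters of $\Gal(F/\QQ)$. Choose $\chi$ as in Proposition \ref{prop:nonvan}, for all these $\psi$ at once. The omitted Euler factors are $p$-units when the conductor of $\chi$ is large, since $\chi(\ell)$ then has large order. The Gauss sums of the characters $\bar\psi\bar\chi$ have total valuation $\frac12v(d_F)$. Hence
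\[ d_F^{-1/2}(\Omega_E^\pm)^d/\Omega_F^\pm \quad\text{is $p$-integral.} \]
With \eqref{eq:pairing}, this gives $v\langle\delta^+, \delta^-\rangle \ge v(\cL_F^\Sigma)$.

\emph{Selmer classes.} Let $\mathbf{T}$ be the algebra generated by the Hecke operators away from $p\mathfrak{n}$ acting on $\mathbf{M}^+$. Let $I$ be the kernel of the eigensystem $\mathbf{T} \to \Zp$ of $\Pi$. Choose $x \in \mathbf{M}^+$ with $\langle x, \delta^-\rangle = 1$. If $t \in \mathbf{T}$ annihilates $I$, then $tx \in \Zp\delta^+$, so the eigenvalue $\langle tx, \delta^-\rangle$ of $t$ is divisible by $\langle\delta^+, \delta^-\rangle$. The Fitting ideal of $I$ annihilates $I$, so
\[ \len I/I^2 \ge v\langle\delta^+, \delta^-\rangle. \]

The reduced ring $\mathbf{T}$ carries a deformation of $E[p]|_{G_F}$, and is generated by its traces. This deformation has cyclotomic determinant and is unramified outside $p\mathfrak{n}$. Its finite quotients are finite flat above $p$, because the forms involved have parallel weight two and level prime to $p$ \cite{Ki06, Ki08}. It therefore gives an injection of $\operatorname{Hom}(I/I^2, \Qp/\Zp)$ into $H^1(F, A)$. The ramification index of $p$ in $F$ divides $p - 1$, so by Lemma \ref{lem:flat} the image lies in $\Sel^\Sigma(F)$.
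\end{proof}

\subsection{The main conjecture}\label{sect:end}

\begin{theorem}\label{thm:main}
For every branch and every level $m$, the element $H_m$ is a unit of $R_m$. Theorems \ref{thmB} and \ref{thmC} hold.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:integral}, each $H(\chi)$ is integral. Comparing Proposition \ref{prop:upper} with Theorem \ref{thm:lower}, we obtain Theorem \ref{thmC}(ii). We also find that $H(\chi)$ is a unit for every even character $\chi \ne 1$ of depth at most $1$.

Every branch has such a character: take $\psi_0$ itself, or a character of order $p$ unramified at $p$ if $\psi_0 = 1$. The rings $R_m$ are local, and the $H_m$ are compatible up to units. So all the $H_m$ are units.

Thus $z_m$ is a basic class. Theorem \ref{thmB} follows by \eqref{eq:bnorm} and base change. If $\chi(p) \ne \pm 1$ and $\chi$ has level $m$, then $z_m$ is non-zero at $\chi$ by Corollary \ref{cor:interp}. Specialising at $\chi$ gives Theorem \ref{thmC}(i).
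\end{proof}

\begin{remark}
Let $\cF$ be any linear form on $H^1(\Qp, W \otimes \theta)$, such as a plus or minus Coleman map. The Selmer complex defined by $\cF$ is represented by the square matrix (III). So Theorem \ref{thm:main} shows that the Fitting ideal of its $H^2$ is generated by the bounded $p$-adic $L$-function $\cF(z_m)$.
\end{remark}

\appendix

\section{Non-vanishing modulo \texorpdfstring{$p$}{p}}\label{app}

\subsection{Setup}

\begin{proposition}\label{prop:nonvan}
Let $\psi$ be a Dirichlet character whose conductor is not divisible by $p^2$. Let $n = j!$ with $j$ sufficiently large. Then for every character $\chi$ of conductor $3^n$, the number
\[ \fg(\psi\chi)\,L(E, \bar\psi\bar\chi, 1)/\Omega_E^\pm \]
is a $p$-adic unit. Here $\fg$ is the Gauss sum and $\pm$ is the sign of $\psi\chi$.
\end{proposition}

He and Yan \cite{HY} prove results of this type for all large $n$, from a general theorem on the distribution of cusps. We must allow $\psi$ to be ramified at $p$, and the restriction on $n$ permits a short argument. The trace computation at the end goes back to Washington \cite{Wa}.

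Absorbing the $3$-part of $\psi$ into $\chi$, we may assume that $3 \nmid N_\psi$. Let $k$ be a finite field of characteristic $p$ containing the values of $\psi$ and the roots of unity of order dividing $3N_\psi$. Let $3^e$ be the order of $\mu_{3^\infty}(k)$.

For a $k$-valued modular symbol $\Phi$ on a congruence subgroup, write $\Phi(x) = \Phi\{\infty, x\}$. Let $[\Phi]$ be its class in the direct limit of the groups $H^1(\Gamma', k)$ over all congruence subgroups $\Gamma'$. This limit is a smooth representation of each $\SL_2(\QQ_\ell)$.

Let $\phi^\pm$ be the reduction of the modular symbol of $f$, normalised by $\Omega_E^\pm$. All symbols $\Phi$ below are linear combinations of the translates $\phi^\pm(x + a)$ with $a \in \QQ$, so they are non-Eisenstein. We use two standard facts \cite[\S 4.5]{DDT}. First, $[\phi^\pm] \ne 0$. Second, by Ihara's lemma, if $\ell \ne p$ and $[\Phi]$ is fixed by $\SL_2(\QQ_\ell)$, then $[\Phi] = 0$. Recall also that an open unbounded subgroup of $\SL_2(\QQ_\ell)$ is the whole group.

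\subsection{Two lemmas on modular symbols}

Put $\Phi_\psi(x) = \sum_a\psi(a)\phi^\pm(x + a/N_\psi)$. For $\zeta \in k$ of order $3^e$, put
\[ \Phi_{\psi, \zeta}(x) = \sum_{i \bmod 3^e}\zeta^i\,\Phi_\psi(x + i/3^e). \]

\begin{lemma}\label{lem:A1}
We have $[\Phi_{\psi, \zeta}] \ne 0$.
\end{lemma}

\begin{proof}
We twist at one prime $\ell$ at a time, leaving $3$ until last. Before the twist at $\ell$, the current symbol $\Phi$ has non-zero class. It satisfies a Hecke relation
\[ \sum_{i \bmod \ell}\Phi\left(\frac{x + i}{\ell}\right) + \varepsilon\,\Phi(\ell x) = a\,\Phi(x). \]

If $\ell = p$, then $a = 0$ and $\varepsilon \ne 0$. So the norm element of the group ring $k[p^{-1}\ZZ/\ZZ]$ does not kill $[\Phi]$. Every non-zero ideal of this ring contains the norm element, so the twisting operator does not kill $[\Phi]$.

If $\ell \ne p$, decompose $[\Phi]$ into eigenvectors for the translations which occur in the twist. Suppose the twist kills $[\Phi]$. Then all the components belonging to primitive additive characters vanish. For $\ell \ne 3$ this holds because Gauss sums are $p$-units. For $\ell = 3$ it holds because the diagonal torus of $\SL_2(\ZZ_3)$ and the map $x \mapsto -x$ permute these components transitively.

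So $[\Phi]$ is invariant under translation by $1/\ell$. By the Hecke relation and induction, it is invariant under translation by every $1/\ell^i$. This contradicts Ihara's lemma.
\end{proof}

\begin{lemma}\label{lem:A2}
Suppose that, for infinitely many $n$ of the form $j!$, we have $\Phi(b/3^n) = 0$ for all $b \equiv 1 \bmod 3^e$. Then $[\Phi] = 0$.
\end{lemma}

\begin{proof}
Let $\Phi$ be invariant under $\Gamma(M)$, with $3^e \mid M$, and let $x \in \QQ$ be $3$-adically close to $-1$. Take $C = 3^n$, with $n$ large in our sequence, and put
\[ g = \begin{pmatrix}(C - 1)x & C - 2\\ C & (C - 1)/x\end{pmatrix}, \qquad w = \begin{pmatrix}0 & -1\\ 1 & 0\end{pmatrix}, \qquad g_0 = \begin{pmatrix}2 & 1\\ -1 & 0\end{pmatrix} \in \SL_2(\ZZ_3). \]
As $n$ grows, $C$ tends to $0$ in $\ZZ_3$ and to $1$ in every other $\ZZ_\ell$. So $g \in \SL_2(\ZZ)$. Moreover $gw^{-1}$ is congruent to $g_0$ modulo the $3$-part of $M$, and to $1$ modulo the rest of $M$.

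We have $g(-1/x) = x$, and $\Phi(g\infty) = 0$ by hypothesis. Hence
\[ \Phi\{\infty, x\} = \Phi\{g\infty, x\} = (\Phi|g)\{\infty, -1/x\} = (\Phi|g_0)\{0, x\}. \]
The set of such $x$ is stable under a congruence subgroup, so $[\Phi]$ is fixed by $g_0$.

The hypothesis also holds for the translate of $\Phi$ by any element of $\ZZ[1/3]$. So $[\Phi]$ is fixed by all the conjugates of $g_0$ under these translations. They form an unbounded set, so $[\Phi] = 0$ by Ihara's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonvan}]
By Birch's formula, the number in question reduces to a non-zero multiple of $\sum_a\chi(a)\Phi_\psi(a/3^n)$. Suppose this sum vanishes, with $n \ge 2e$.

Let $b \equiv 1 \bmod 3^e$. Multiply the sum by $\chi(b)^{-1}$ and take the trace to $k$. Only the terms with $a \equiv \pm b \bmod 3^{n-e}$ survive, and we obtain $\Phi_{\psi, \zeta}(b/3^n) = 0$, where $\zeta = \chi(1 + 3^{n-e})$. If this happens for infinitely many $n = j!$, then some $\zeta$ occurs infinitely often. This contradicts Lemmas \ref{lem:A1} and \ref{lem:A2}.
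\end{proof}

\end{document}
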